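\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\epsilon}
\newcommand{\half}{\tfrac12}

\begin{document}
\title{Local energy decay of self-gravitating massive scalar fields outside spherically symmetric black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Einstein--Maxwell--Klein--Gordon equations in spherical symmetry, for a neutral scalar field of arbitrary positive mass. We prove that every asymptotically flat solution with a trapped sphere and no antitrapped sphere converges to a subextremal Reissner--Nordstr\"om solution on each bounded range of radii outside the event horizon. The limit is Schwarzschild when the charge vanishes. No smallness is assumed. The proof has two steps. We propagate information outwards from the horizon to show that all late-time limits are static, and we then show that these limits carry no scalar field. The method also applies with a cosmological constant and to non-monotone potentials.
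\end{abstract}

\section{Introduction}

A black hole formed in gravitational collapse is expected to settle down to a stationary state. For a \emph{massless} scalar field in spherical symmetry this is known for large data, by the work of Christodoulou \cite{Ch} and of Dafermos and Rodnianski \cite{DR}; see also \cite{LO}. A \emph{massive} field behaves differently. It forms boson stars, it has long-lived quasi-bound states around a black hole, and its linear tails decay only like $t^{-5/6}$ \cite{PSV}. Without spherical symmetry it can even support stationary hair \cite{CS}.

For massive fields in spherical symmetry, the general structure of the Penrose diagram is known \cite{Da2,Da3,Ko}. Hair has been excluded for static solutions \cite{Be,He,Su} and for time-periodic ones \cite{Da1}. Linear decay is proved in \cite{PSV,SV}. Nonlinear convergence is known for small perturbations of Schwarzschild--anti-de Sitter \cite{HS}. Stability of Schwarzschild has recently been obtained for the massless Einstein--Dirac system \cite{Tr}. To our knowledge, convergence for a massive scalar field in the asymptotically flat case has remained open, even for small perturbations of Schwarzschild. Work on the black hole interior takes it as a hypothesis \cite{VdM}.

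In this paper we prove this convergence for data of any size. We consider
\begin{equation}\label{EMKG}
\begin{split}
&\mathrm{Ric}-\half Rg+\Lambda g=2T,\qquad \Box_g\phi=\nabla V(\phi),\qquad dF=d{*F}=0,\\
&T_{\mu\nu}=\partial_\mu\phi\cdot\partial_\nu\phi+F_{\mu\alpha}F_\nu{}^{\alpha}-g_{\mu\nu}\big(\half\partial^\alpha\phi\cdot\partial_\alpha\phi+V(\phi)+\tfrac14F_{\alpha\beta}F^{\alpha\beta}\big).
\end{split}
\end{equation}
The field $\phi$ takes values in $\R^N$, so complex fields are included. The main example is $V=\half m^2|\phi|^2$ with $m>0$. More generally we use the following conditions.
\begin{description}
\item[(V1)] $V\ge0$ is smooth and tends to $\infty$ at infinity, and its derivatives of order at most two are polynomially bounded.
\item[(V2)] $V(\phi)=V_0(|\phi|)$, with $V_0(0)=0$ and $V_0'(y)>0$ for $y>0$.
\end{description}
In spherical symmetry $F$ is determined by a constant charge $Q$, and we write
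\begin{equation}\label{Metric}
g=2e^{\sigma}\,dU\,dv+r^2d\omega^2 .
\end{equation}
Here $v$ increases to the future along the outgoing rays $\{U=\mathrm{const}\}$. The coordinate $U$ increases \emph{outwards}, that is to the past, along the ingoing rays $\{v=\mathrm{const}\}$. The renormalized Hawking mass $\varpi$ is defined by
\begin{equation}\label{Mass}
f:=2e^{-\sigma}r_Ur_v=1-\frac{2\varpi}{r}+\frac{Q^2}{r^2}-\frac{\Lambda r^2}{3}.
\end{equation}
We denote by $\Sigma_v(R)$ the piece of the ingoing ray that joins the event horizon to the first sphere of radius $R$, and by $\partial_r$ the derivative along it. Our main result is

\begin{thm}\label{Main}
Let $\Lambda=0$ and let $V$ satisfy (V1) and (V2). Consider smooth data on the ingoing segment $\{U_1\le U\le U_0,\ v=1\}$ and the outgoing ray $\{U=U_0,\ v\ge1\}$ such that
\begin{itemize}
\item[(a)] on the outgoing ray, $r_U>0$, $r\to\infty$ and $\varpi\le M<\infty$;
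\item[(b)] the sphere $(U_1,1)$ is trapped, that is $r_v(U_1,1)<0$.
\end{itemize}
Then the maximal development has a future complete event horizon, along which $r$ tends to a limit $r_+>|Q|$. The number $M_f=\half(r_++Q^2/r_+)$ is at most $M$, and for every $R>r_+$,
\begin{equation}\label{Decay}
\lim_{v\to\infty}\ \sup_{\Sigma_v(R)}\big(|\phi|+|\partial_r\phi|+|\varpi-M_f|\big)=0 .
\end{equation}
\end{thm}

By (\ref{dMass}) below, the energy of the scalar field on an achronal segment is the difference of the values of $\varpi$ at its ends. Thus (\ref{Decay}) gives decay of the local energy. By (\ref{EF}), it also gives uniform convergence on $\{r\le R\}$ of the metric in Eddington--Finkelstein coordinates to the Reissner--Nordstr\"om metric of mass $M_f$.

Small finite-mass perturbations of subextremal Reissner--Nordstr\"om data satisfy (a) and (b). For them $M_f$ is close to the unperturbed mass, because it lies between $M$ and the initial value of $\varpi$ on the horizon. So Theorem \ref{Main} contains the asymptotic stability of this family, Schwarzschild included, in the sense of (\ref{Decay}).

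We also prove a version for every $\Lambda$ (Theorem \ref{Horizon}), which uses no boundary condition at infinity, and a version without (V2) (Theorem \ref{General}). We obtain no rate of decay, so we do not verify the quantitative hypotheses of \cite{VdM}. We do not treat charged scalar fields.

The proof adapts the way in which Daud\'e and Kamran \cite{DK} exclude bound states of massive Dirac fields on the Myers--Perry metric. In their argument a mode is determined by its amplitude at the horizon, because the coefficients of the radial system are integrable there. Square integrability forces this amplitude to vanish, and local decay then follows by compactness. Neither the mass of the field nor the behaviour at infinity matters in this mechanism, which is why it can be used for large nonlinear solutions.

Firstly, the Raychaudhuri equation supplies the square integrability: $\int v|\phi_v|^2dv<\infty$ along the horizon, where $v$ is an affine parameter. We then prove a quantitative, nonlinear form of the determination by horizon data. Working with the affine parameter is essential, since we do not know in advance that the surface gravity is positive, or even that $\phi$ is bounded. It follows that every late-time limit is static. Secondly, we show that a static limit with $\phi\neq0$ would contain spheres on which $r$ decreases in the outgoing direction. This is impossible outside a black hole.

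Several ingredients have precedents. Uniqueness from the horizon was used for exactly periodic solutions by Dafermos \cite{Da1}. Deducing attraction from the rigidity of non-radiating limit trajectories is the scheme of Komech and his collaborators \cite{KK}. Proposition \ref{Existence} follows the arguments of \cite{Da2,Da3}. The static analysis uses identities of Bekenstein \cite{Be} and Sudarsky \cite{Su}, although our static solutions are not known to be asymptotically flat.

Section \ref{Equations} gives the equations and constructs the event horizon. Section \ref{Limits} shows that late-time limits are static and proves Theorem \ref{Main}. Section \ref{Potentials} treats general potentials. The static solutions are studied in Appendix \ref{Static}.

\section{The field equations in spherical symmetry}\label{Equations}

\subsection{Double null form}

Set $W(r,\phi)=1-Q^2/r^2-\Lambda r^2-2r^2V(\phi)$. For the metric (\ref{Metric}), the system (\ref{EMKG}) consists of the Raychaudhuri equations
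\begin{equation}\label{Ray}
\partial_U(e^{-\sigma}r_U)=-re^{-\sigma}|\phi_U|^2,\qquad \partial_v(e^{-\sigma}r_v)=-re^{-\sigma}|\phi_v|^2,
\end{equation}
and the wave equations
\begin{align}
\partial_U(rr_v)&=\partial_v(rr_U)=\half e^\sigma W,\label{Er}\\
r\phi_{Uv}&=-r_U\phi_v-r_v\phi_U+\half re^\sigma\nabla V(\phi),\label{Ephi}\\
\sigma_{Uv}&=-2\phi_U\cdot\phi_v+\frac{2r_Ur_v}{r^2}-e^\sigma\Big(\frac1{r^2}-\frac{2Q^2}{r^4}\Big).\label{Esigma}
\end{align}
With $Z=(r,\phi,\sigma)$, the last three equations have the form
\begin{equation}\label{System}
Z_{Uv}=B(r)(Z_U,Z_v)+G(Z),
\end{equation}
where $B(r)$ is bilinear, and $B$ and $G$ are smooth for $r>0$. This system is invariant under the boosts $Z(U,v)\mapsto Z(U/n,nv)$, $n>0$.

We use the standard local theory of the characteristic problem (see \cite{Da3,Ko}). Smooth data satisfying (\ref{Ray}) have a unique maximal smooth development. The solution continues as long as $Z$, $Z_U$, $Z_v$ and $1/r$ remain bounded.

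Where $r_U>0$ we put $k=e^\sigma/r_U$. Then
\begin{equation}\label{k}
r_v=\half fk,\qquad \partial_U\log k=\frac{r|\phi_U|^2}{r_U},\qquad \partial_v\log(rr_U)=\frac{kW}{2r},
\end{equation}
and
\begin{equation}\label{dMass}
\varpi_U=\frac{r^2f|\phi_U|^2}{2r_U}+r^2Vr_U,\qquad \varpi_v=\frac{r^2|\phi_v|^2}{k}+r^2Vr_v .
\end{equation}
Define an advanced time by $d\tau=k\,dv$, with $k$ evaluated on the horizon, and let $r_h(v)$ be the radius of the horizon. Then
\begin{equation}\label{EF}
g=-fe^{2\delta}d\tau^2+2e^\delta d\tau\,dr+r^2d\omega^2,\qquad \delta=\int_{r_h(v)}^{r}r'|\partial_r\phi|^2dr' .
\end{equation}

\subsection{Black hole exteriors}

\begin{definition}
A \emph{black hole exterior} is a smooth solution on a relatively open subset
$$\D=\{0\le U\le U_0,\ 1\le v<v_+(U)\}$$
of $[0,U_0]\times[1,\infty)$, with $v_+$ non-increasing, such that
\begin{description}
\item[(B1)] on the horizon $\{U=0\}$, $r$ is bounded and $r_U>0$;
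\item[(B2)] for each $U>0$, $r\to\infty$ as $v\to v_+(U)$.
\end{description}
\end{definition}

By (\ref{Ray}) and (B2) we have $r_v>0$ for $U>0$, and hence $r_v\ge0$ on $\D$. We denote by $r_+$ the limit of $r$ along the horizon. The function $v_+$ is allowed to vary so as to include a timelike infinity when $\Lambda<0$.

\begin{prop}\label{Existence}
Let $\Lambda=0$ and $V\ge0$, and let the data satisfy (a) and (b). There is $U_H\in(U_1,U_0)$ such that the solution exists on $[U_H,U_0]\times[1,\infty)$ and, after a translation of $U$, is a black hole exterior there. In this region $r_U>0$ and $\varpi\le M$. Moreover $r_+>|Q|$.
\end{prop}
\textbf{Proof}. By (\ref{Ray}) and (a), $r_U>0$ throughout the development.

\emph{Continuation.} Suppose that the solution exists with $r_v\ge0$ on $[U',U_0]\times[1,v')$, where $v'<\infty$. By monotonicity, $r$, $1/r$ and $\varpi$ are bounded there, with $\varpi\le M$, and $k\le k(U_0,v)$ is bounded. By (\ref{dMass}), $\int|\phi_v|^2k^{-1}dv$ is bounded on each outgoing ray. Hence $\int|\phi_v|dv$ and $\phi$ are bounded. By (\ref{k}), $\log r_U$ is bounded, and so is $e^\sigma=kr_U$.

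Integrating $\partial_v(r\phi_U)=-r_U\phi_v+\half re^\sigma\nabla V$ now bounds $\phi_U$. Then (\ref{k}) bounds $\log k$, $\sigma$ and $r_v$. Finally (\ref{Ephi}) bounds $\phi_v$, and (\ref{Esigma}) bounds $\sigma_U$ and $\sigma_v$. So the solution continues beyond $v'$.

\emph{The horizon.} Let $I$ be the set of $U$ whose outgoing ray exists for all $v\geq1$ and has $r\to\infty$. It is an interval containing $U_0$, and $r_v>0$ on these rays. Put $U_H=\inf I$. By continuity and the previous step, the ray $U_H$ exists for all $v$ and has $r_v\ge0$. In particular $U_H>U_1$.

Suppose that $r(U_H,v_1)>2M$ for some $v_1$. Then $f>0$ at this point, so $r_v>0$ on the ray $U_H$ for $v\le v_1$, by (\ref{Ray}). Choose $U'<U_H$ so close to $U_H$ that $r_v>0$ on $[U',U_0]\times[1,v_1]$ and $r(U',v_1)>2M$.

For $v\ge v_1$, as long as $r_v$ stays positive on $[U',U_0]$, we have $r\ge r(U',v_1)$ and $\varpi\le M$, so that $f\ge c>0$. Thus $r_v$ never vanishes, and the solution exists for all $v$ on $[U',U_0]$. By (\ref{k}) and (\ref{dMass}), $\partial_U\log k\le2\varpi_U/(rf)$. Therefore
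$$r_v(U',v)\ge c'k(U_0,v)\ge c''r_v(U_0,v),\qquad v\ge v_1 .$$
This gives $U'\in I$, a contradiction. So $r\le2M$ on the ray $U_H$, and (B1) and (B2) hold.

\emph{Subextremality.} If $r_+\le|Q|$, then $r<|Q|$ and $W<0$ on $[U_1,U_H)\times\{1\}$. By (\ref{Er}), $rr_v$ then increases as $U$ decreases from $U_H$. This contradicts (b). $\diamondsuit$

\section{Late-time limits}\label{Limits}

In this section $\Lambda$ is arbitrary, $V$ satisfies (V1), and $Z$ is a black hole exterior. We reparametrize $v$, keeping the initial value $1$, so that
$$\sigma(0,v)=0 .$$
Thus $v$ is an affine parameter on the horizon.

\subsection{Estimates on the horizon}

\begin{lemma}\label{Flux}
We have
\begin{equation}\label{FluxEq}
\int_1^{v_+(0)}v\,|Z_v(0,v)|^2dv<\infty .
\end{equation}
If $v_+(0)=\infty$, then $vr_v(0,v)\to0$ as $v\to\infty$.
\end{lemma}
\textbf{Proof}. On the horizon, (\ref{Ray}) reads $r_{vv}=-r|\phi_v|^2$, and $r_v\ge0$. Hence $\int r|\phi_v|^2dv\le r_v(0,1)$, and
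$$(v-1)r_v(0,v)+\int_1^v(v'-1)\,r|\phi_v|^2dv'=r(0,v)-r(0,1)\le r_+ .$$
This bounds $\int v|\phi_v|^2dv$ and $vr_v$. It therefore also bounds $\int vr_v^2\,dv\le r_+\sup(vr_v)$. The last assertion follows from concavity, which gives $vr_v(0,v)\le2\big(r(0,v)-r(0,v/2)\big)$. $\diamondsuit$

\subsection{Propagation from the horizon}

A boost invariant solution $\bar Z(U,v)=\zeta(Uv)$ of (\ref{System}) is given by a solution of
\begin{equation}\label{ODE}
(x\zeta_x)_x=xB(\bar r)(\zeta_x,\zeta_x)+G(\zeta),\qquad \zeta=(\bar r,\bar\phi,\bar\sigma).
\end{equation}
For each $\phi_*\in\R^N$, this equation has a unique smooth solution with $\zeta(0)=(r_+,\phi_*,0)$. Near $x=0$ it is obtained by contraction, after integrating (\ref{ODE}) from $0$ and dividing by $x$. We call it the \emph{static solution with horizon value $\phi_*$}. We denote by $[0,x_*)$ its maximal interval of existence with $\bar r>0$.

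By (V1) there is $q\ge0$ such that $|DG(Z)|\le C(1+|\phi|)^q$ when $\log r$ and $\sigma$ are bounded. Put $\alpha=1/(4q+4)$. For $D=Z-\bar Z$ we write
$$[D]=|r-\bar r|+|\sigma-\bar\sigma|+v^\alpha|\phi-\bar\phi| .$$
The next lemma is the main estimate. Its constants do not depend on $v_0$, and its weights allow $\phi$ to be far from $\bar\phi$ when $v$ is small.

\begin{lemma}\label{Stability}
Fix a static solution and $X\in(0,x_*)$. There are $\e_0,C>0$ with the following property. Let $0<v_0<v_1\le1$ and $\e\le\e_0$. Let $Z$ be any smooth solution of (\ref{System}) on $[0,X]\times[v_0,v_1]$ such that
\begin{equation}\label{Hyp}
\sup_v\,[D](0,v)\le\e,\qquad \int_{v_0}^{v_1}v|D_v(0,v)|^2dv\le\e^2,\qquad \sup_U|D_U(U,v_0)|\le\e v_0^{1/2}.
\end{equation}
Then $[D]\le C\e$ and $|D_U|\le C\e v^{1/2}$ on the whole rectangle.
\end{lemma}
\textbf{Proof}. We evolve in the variable $U$. Define the continuous functions
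$$a(U)=\sup_v\frac{|D_U(U,v)|}{v^{1/2}},\qquad b(U)=\Big(\int_{v_0}^{v_1}v|D_v(U,v)|^2dv\Big)^{1/2},\qquad d(U)=\e+\int_0^Ua .$$
Then $[D](U,v)\le3d(U)$. We work on an interval starting at $U=0$ on which $b+d\le\eta$. Here $\eta\le1$ is small enough to ensure $r\ge\half\min_{[0,X]}\bar r$, and it is decreased once more below.

On this interval $|B(r)-B(\bar r)|\le Cd$, and
$$|G(Z)-G(\bar Z)|\le Cd\,v^{-\alpha(q+1)}=Cd\,v^{-1/4}.$$
Moreover $|\bar Z_U|\le Cv$ and $|\bar Z_v|\le C$. Subtracting the equations for $Z$ and $\bar Z$ gives
\begin{equation}\label{Diff}
|D_{Uv}|\le C\big(|D_U|+|D_U||D_v|+v|D_v|+d\,v^{-1/4}\big).
\end{equation}

We first integrate (\ref{Diff}) in $v$. By Cauchy--Schwarz, $\int_{v_0}^v(v')^{1/2}|D_v|\,dv'\le b\,v^{1/2}$. Therefore
$$|D_U(U,v)|\le Cv^{1/2}(d+b+ab)+C\int_{v_0}^v|D_U(U,v')|\,dv' .$$
Gronwall's inequality yields $a\le C(d+b+ab)$. For $\eta$ small the last term is absorbed, and
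\begin{equation}\label{aBound}
a\le C(b+d).
\end{equation}

We next integrate (\ref{Diff}) in $U$ and take the norm in $L^2(v\,dv)$. This gives
$$b(U)\le\e+C\int_0^U(a+ab+b+d).$$
Together with (\ref{aBound}) and the definition of $d$, we get $b+d\le2\e+C\int_0^U(b+d)$. Hence $b+d\le2e^{CX}\e$. If $2e^{CX}\e_0<\eta$, this improves the assumption $b+d\le\eta$, which then holds on all of $[0,X]$ by continuity. The lemma follows from (\ref{aBound}). $\diamondsuit$

\subsection{Static limits}

We call a static solution \emph{admissible} if, on all of $[0,x_*)$,
\begin{equation}\label{Adm}
(e^{-\bar\sigma}\bar r_x)_x=-\bar re^{-\bar\sigma}|\bar\phi_x|^2\qquad\text{and}\qquad\bar r_x\ge0 .
\end{equation}

\begin{prop}\label{Limit}
\begin{itemize}
\item[(i)] The horizon is future complete, that is $v_+(0)=\infty$.
\item[(ii)] The function $\phi(0,v)$ has at least one finite limit point as $v\to\infty$.
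\item[(iii)] Suppose that $n_j\to\infty$ and $\phi(0,n_j)\to\phi_*$. Let $\zeta$ be the static solution with horizon value $\phi_*$, and let $X<x_*$. Then $[0,X/n_j]\times\{n_j\}\subset\D$ for large $j$, and
\begin{equation}\label{Conv}
\begin{split}
Z(x/n_j,n_j)&\to\zeta(x)\quad\text{in }C^1([0,X]),\\
n_j\,r_v(x/n_j,n_j)&\to x\bar r_x(x)\quad\text{in }C^0([0,X]).
\end{split}
\end{equation}
Moreover $\zeta$ is admissible.
\end{itemize}
\end{prop}
\textbf{Proof}. Write $Z^n(U,v)=Z(U/n,nv)$. The integral in (\ref{FluxEq}) is invariant under this rescaling, and $\bar Z$ is constant on $\{U=0\}$.

For any fixed $w\in[1,v_+(0))$, the segment $[0,X/n]\times\{w\}$ lies in $\D$ when $n$ is large. On $\{v=w/n\}$, both $Z^n_U$ and $\bar Z_U$ are $O(1/n)$. So the third condition in (\ref{Hyp}) holds for $Z^n$, with $v_0=w/n$, for any given $\e$ and all large $n$.

(i) Suppose that $v_+(0)<\infty$. By (\ref{FluxEq}), $\phi(0,v)$ has a limit $\phi_*$. Take the corresponding static solution and any $X\in(0,x_*)$. Choose $w$ close to $v_+(0)$, and then $n\geq v_+(0)$ large. For every $w'\in(w,v_+(X/n))$, the conditions (\ref{Hyp}) hold with $\e=\e_0$ for $Z^n$ on $[0,X]\times[w/n,w'/n]$. By Lemma \ref{Stability}, $r$ is bounded on the ray $U=X/n$. This contradicts (B2).

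(ii) Otherwise $|\phi(0,v)|\to\infty$, so $W\to-\infty$ along the horizon. Since $\partial_v(rr_U)=W/2$ there, $r_U$ becomes negative. This contradicts (B1).

(iii) Let $\e\le\e_0$, and write $n=n_j$. For $w/n\le v\le1$, Cauchy--Schwarz gives
$$|\phi(0,nv)-\phi_*|\le|\phi(0,n)-\phi_*|+\Big(\log\frac1v\Big)^{1/2}\Big(\int_w^\infty v'|\phi_v(0,v')|^2dv'\Big)^{1/2}.$$
The function $v^\alpha(\log(1/v))^{1/2}$ is bounded on $(0,1]$. Choosing first $w$ and then $j$ large, we obtain (\ref{Hyp}) for $Z^n$ on every rectangle $[0,X]\times[w/n,v_1]$ with $v_1\le1$ on which $Z^n$ is defined.

Lemma \ref{Stability} bounds $r$ on these rectangles independently of $v_1$. So (B2) implies $v_+(X/n)>n$, and we may take $v_1=1$. As $\e$ is arbitrary, the first limit in (\ref{Conv}) follows.

For the second limit, (\ref{Er}) gives
$$n\,(rr_v)(x/n,n)=n\,(rr_v)(0,n)+\half\int_0^x(e^\sigma W)(x'/n,n)\,dx' .$$
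By Lemma \ref{Flux}, the right side tends to $\half\int_0^xe^{\bar\sigma}W(\bar r,\bar\phi)\,dx'=x\bar r\bar r_x$. Since $r_v\ge0$, we get $\bar r_x\ge0$. Finally, the integrated form of the first equation in (\ref{Ray}) passes to the $C^1$ limit. This proves (\ref{Adm}). $\diamondsuit$

\subsection{Local energy decay I}

Define $M_f$ by requiring that
$$\bar f(r)=1-\frac{2M_f}{r}+\frac{Q^2}{r^2}-\frac{\Lambda r^2}3$$
vanish at $r_+$, and put $\kappa=\half\bar f'(r_+)=(1-Q^2/r_+^2-\Lambda r_+^2)/(2r_+)$. When $\kappa>0$, let $r_c$ be the next zero of $\bar f$, with $r_c=\infty$ if there is none.

\begin{thm}\label{Horizon}
Let $\Lambda\in\R$ and let $V$ satisfy (V1) and (V2). In every black hole exterior, the horizon is future complete, $\kappa\ge0$, and $\phi\to0$ and $\varpi\to M_f$ along the horizon. If $\kappa>0$, then (\ref{Decay}) holds for every $R\in(r_+,r_c)$.
\end{thm}
\textbf{Proof}. By Proposition \ref{Limit}, every finite limit point of $\phi(0,v)$ is the horizon value of an admissible static solution. By Proposition \ref{NoHair}, it is therefore $0$. Such a limit point exists. If $\phi(0,v)$ did not tend to $0$, then by continuity $|\phi(0,v)|$ would take some value $c>0$ at arbitrarily late times, and there would be a nonzero limit point. So $\phi(0,v)\to0$.

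It follows that (\ref{Conv}) holds along every sequence, with the same limit $\zeta$. This limit is described in Lemma \ref{Vacuum}, which gives $\kappa\ge0$. By (\ref{Mass}) and (\ref{Conv}),
$$f(x/v,v)\to2xe^{-\bar\sigma}\bar r_x^2$$
uniformly on $[0,X]$. Taking $x=0$ shows that $\varpi\to M_f$ along the horizon.

If $\kappa>0$, Lemma \ref{Vacuum} shows that $\bar r_x>0$, that the limit of $f$ is $\bar f(\bar r)$, and that $\bar r(X)>R$ for some $X<x_*$. Thus $\Sigma_v(R)\subset\{U\le X/v\}$ for large $v$. On this set $\phi$, $\partial_r\phi=\phi_U/r_U$ and $\varpi-M_f$ tend uniformly to $0$. $\diamondsuit$\\

\noindent\textbf{Proof of Theorem \ref{Main}}. Proposition \ref{Existence} gives a black hole exterior with $r_+>|Q|$ and $\varpi\le M$. Since $\Lambda=0$, we have $\kappa>0$ and $r_c=\infty$. Theorem \ref{Horizon} now gives all the assertions. $\diamondsuit$

\begin{remark}
If $Q=0$ and $\Lambda\le0$, then $\kappa>0$ automatically. In that case every black hole exterior converges to Schwarzschild or Schwarzschild--anti-de Sitter, and no trapped sphere need be assumed. In the degenerate case $\kappa=0$ we claim no convergence away from the horizon.
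\end{remark}

\section{General nonnegative potentials}\label{Potentials}

We now drop (V2), so that the Higgs potential, for example, is allowed. A static limit may then end at a horizon of cosmological type. To control this case we follow the ingoing rays beyond the region described by Proposition \ref{Limit}. Throughout this section $Q=\Lambda=0$, $V$ satisfies (V1), and $Z$ is the exterior given by Proposition \ref{Existence}, normalized as in Section \ref{Limits}.

\subsection{Limits with a second horizon}

Introduce the coordinates $t=\log v$ and $s=v\int_0^Ue^\sigma dU'$, and put $A=2v\,\partial_vs$. The outgoing vector field $Y=2v\partial_v$ becomes $Y=2\partial_t+A\partial_s$. On the horizon $s=A=0$ and $A_s=2$. The field equations give
\begin{align}
r_{ss}&=-r|\phi_s|^2,& \partial_s(rYr)&=W,\label{N1}\\
\partial_s(rY\phi)&=r\nabla V-(Yr)\phi_s,& A_{ss}&=-2\phi_s\cdot Y\phi-\frac{2(1-r_sYr)}{r^2}.\label{N2}
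\end{align}
Also $r_s>0$ and $Yr\ge0$. For a static solution, $s$ and $A$ are the functions used in Appendix \ref{Static}, and $s$ ranges over an interval $[0,s_*)$.

\begin{prop}\label{Nariai}
Let $\phi_*$ be a finite limit point of $\phi$ along the horizon, and suppose that its static solution has $s_*<\infty$. Then $\nabla V(\phi_*)=0$ and $2r_+^2V(\phi_*)=1$.
\end{prop}
\textbf{Proof}. Let $\phi\to\phi_*$ on the horizon along times $t_j\to\infty$. All limits below are taken as $j\to\infty$, uniformly for $t\in J_j=[t_j,t_j+1]$. Put $h(t)=|Y\phi|_{s=0}$. By Lemma \ref{Flux}, $\int_{J_j}h^2dt\to0$. So $\phi\to\phi_*$ on the horizon uniformly on $J_j$. By Proposition \ref{Limit}, $(r,\phi)\to(\bar r,\bar\phi)$ in $C^1$ with respect to $s$, on compact subsets of $[0,s_*)$.

In particular $r_s$ is bounded at $s=0$, and hence for all $s$ by concavity. Since $r(U_0,v)\to\infty$, the ingoing rays reach $S=s_*+1$ for large $j$. By (\ref{N1}) and $r_s>0$, the integral $\int_0^S|\phi_s|^2ds$ is bounded. Thus $r$ and $\phi$ are bounded and uniformly H\"older continuous in $s$ on $[0,S]$. Let $r_1$ and $\phi_1$ be the limits of $\bar r$ and $\bar\phi$ at $s_*$.

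\emph{Step 1: the limit is constant beyond $s_*$.} The function $rYr$ is nonnegative on $[0,S]$, and its $s$-derivative is $W$. At $s_*$ it tends to the value of $\bar A\bar r\bar r'$, which is $0$ by Lemma \ref{End}. Near $s_*$ we have $W=W(r_1,\phi_1)+O(|s-s_*|^{1/2})+o(1)$. Nonnegativity on both sides of $s_*$ therefore forces $W(r_1,\phi_1)=0$.

By Proposition \ref{Positive}, $\bar A'(s_*)<0$ and $\bar\phi'$ is bounded. So (\ref{Constraint}) gives $\bar r'(s_*)=0$. As $r_s$ is positive and non-increasing, it tends to $0$ on $[s_*,S]$. By (\ref{N1}),
\begin{equation}\label{Flat}
\int_{s_*}^S|\phi_s|^2ds\to0 .
\end{equation}
Hence $(r,\phi)\to(r_1,\phi_1)$ uniformly on $[s_*,S]$.

\emph{Step 2: $\nabla V(\phi_1)=0$.} Integrate the first equation in (\ref{N2}) from the horizon. On $[0,s_*]$, the function $Yr$ converges uniformly and $\phi_s$ converges weakly in $L^2$. So the integral over $[0,s_*]$ tends to the value of $\bar r\bar A\bar\phi'$ at $s_*$, which is $0$ by Lemma \ref{End}. Using (\ref{Flat}), we obtain
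$$Y\phi=(s-s_*)\nabla V(\phi_1)+O(h(t))+o(1)\qquad\text{on }[s_*,S].$$
The two equations (\ref{N2}) also give $|Y\phi|+|A|\le C(1+h(t))$ on $[0,S]$.

Now integrate $2\phi_t=Y\phi-A\phi_s$ over $[s_*,S]\times J_j$. The left side tends to $0$ by Step 1. The term $A\phi_s$ contributes $o(1)$ by (\ref{Flat}). The term $Y\phi$ contributes $\half\nabla V(\phi_1)+o(1)$. Hence $\nabla V(\phi_1)=0$.

\emph{Step 3: the static solution is constant.} By (\ref{S}) and Lemma \ref{End},
$$\bar r^2\bar A\bar\phi'(s)=-\int_s^{s_*}\bar r^2\,\nabla V(\bar\phi)\,ds' .$$
Near $s_*$ we have $\bar A\ge c(s_*-s)$, and therefore $|\bar\phi'(s)|\le C\sup_{[s,s_*]}|\bar\phi-\phi_1|$. This forces $\bar\phi=\phi_1$ near $s_*$, and then on $[0,s_*)$ by uniqueness for ordinary differential equations. It follows that $\bar r''=0$, so $\bar r'=0$. Thus $(r_1,\phi_1)=(r_+,\phi_*)$, and $W(r_+,\phi_*)=0$. $\diamondsuit$

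\subsection{Local energy decay II}

\begin{thm}\label{General}
Let $Q=\Lambda=0$, let $V$ satisfy (V1), and let the data satisfy (a) and (b). The event horizon is future complete, and one of the following holds.
\begin{itemize}
\item[(i)] The solution converges to Schwarzschild: for every $R>r_+$,
$$\lim_{v\to\infty}\ \sup_{\Sigma_v(R)}\big(V(\phi)+|\partial_r\phi|+|\varpi-r_+/2|\big)=0 .$$
\item[(ii)] Along the horizon, $\nabla V(\phi)\to0$ and $V(\phi)\to1/(2r_+^2)$.
\end{itemize}
\end{thm}
\textbf{Proof}. By Propositions \ref{Limit}, \ref{Nariai} and \ref{Positive}, every finite limit point $\phi_*$ of $\phi(0,v)$ is a critical point of $V$ with $V(\phi_*)\in\{0,1/(2r_+^2)\}$. These points lie in a bounded set by (V1), and at least one limit point exists. By continuity $\phi(0,v)$ is bounded, since otherwise it would have a limit point on every large sphere.

The set of limit points of $V(\phi(0,v))$ is an interval, so it is one of the two values above. If it is $1/(2r_+^2)$, we have (ii). If it is $0$, every sequence of times tending to infinity has a subsequence along which (\ref{Conv}) holds with $V(\phi_*)=0$. The limit is then given by Lemma \ref{Vacuum}, with $\kappa=1/(2r_+)$, and (i) follows as in the proof of Theorem \ref{Horizon}. $\diamondsuit$\\

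Case (ii) describes a horizon of Nariai type. It requires $1/(2r_+^2)$ to be a critical value of $V$, which by Sard's theorem restricts $r_+$ to a set of measure zero. We do not know whether it occurs.

\appendix
\section{Static solutions and absence of scalar hair}\label{Static}

Let $\zeta=(r,\phi,\sigma)$ be an admissible static solution; in this appendix we omit the bars on its components. Put
$$s=\int_0^xe^\sigma dx',\qquad A=2xe^\sigma,$$
so that the metric is $-A\,dt^2+2\,dt\,ds+r^2d\omega^2$. The variable $s$ ranges over $[0,s_*)$, and primes denote $d/ds$. We have $A(0)=0$, $A'(0)=2$, $r'\ge0$, and $A>0$ for $s>0$.

Equations (\ref{Adm}), (\ref{Er}) and (\ref{Ephi}) become
\begin{equation}\label{S}
r''=-r|\phi'|^2,\qquad (Arr')'=W,\qquad (r^2A\phi')'=r^2\nabla V(\phi).
\end{equation}
The first two of these give
\begin{equation}\label{Constraint}
A'rr'+Ar'^2-Ar^2|\phi'|^2=W .
\end{equation}
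Equation (\ref{Esigma}) reads $A''=-2A|\phi'|^2-2(1-Ar'^2)/r^2+4Q^2/r^4$. Combined with (\ref{Constraint}), it gives
\begin{equation}\label{SA}
(r^2A')'=\frac{2Q^2}{r^2}-2\Lambda r^2-4r^2V(\phi).
\end{equation}

\begin{lemma}\label{End}
If $s_*<\infty$, then $\phi$ extends continuously to $s_*$, and $r$ and $A$ extend as $C^1$ functions. Moreover $A$ and $A\phi'$ tend to $0$ at $s_*$.
\end{lemma}
\textbf{Proof}. Since $r'\ge0$, the first equation in (\ref{S}) gives $\int r|\phi'|^2ds\le r'(0)$. Together with (\ref{SA}), this proves the extension properties.

Suppose that $A(s_*)>0$. Then $x_*<\infty$, because $d\log x=2\,ds/A$. Near $s_*$, the functions $\sigma=\log(A/2x)$, $x\sigma_x=\half A'-1$ and $\phi'$ are bounded, the last one by (\ref{S}). So $\zeta$ continues beyond $x_*$, a contradiction.

Hence $A\le C(s_*-s)$. By (\ref{S}), $r^2A\phi'$ has a limit at $s_*$. This limit is zero, because $\phi'\in L^2$. $\diamondsuit$

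\begin{lemma}\label{Vacuum}
If $V(\phi_*)=0$, then $\phi\equiv\phi_*$ and $r=r_++\kappa s$, with $\kappa\ge0$. If $\kappa>0$, then $Ar'^2=\bar f(r)$ and $r$ runs through $[r_+,r_c)$.
\end{lemma}
\textbf{Proof}. As $V\ge0$, we have $\nabla V(\phi_*)=0$, so $\phi$ is constant by uniqueness. Then $r'$ is constant, and (\ref{Constraint}) at $s=0$ gives $r'=\kappa$. Since $W=\frac{d}{dr}(r\bar f)$, the second equation in (\ref{S}) gives $\kappa^2A=\bar f(r)$ when $\kappa>0$. The last assertion follows from Lemma \ref{End}. $\diamondsuit$

\begin{prop}\label{NoHair}
If $V$ satisfies (V1) and (V2), every admissible static solution has $\phi_*=0$.
\end{prop}
\textbf{Proof}. Suppose that $\phi_*\ne0$. By symmetry and uniqueness, $\phi=y\,\phi_*/|\phi_*|$ with $y(0)>0$, and
\begin{equation}\label{y}
r^2Ay'=\int_0^sr^2V_0'(y)\,ds' .
\end{equation}
So $y$ is increasing, and the right side of (\ref{y}) is positive and increasing. By Lemma \ref{End}, this forces $s_*=\infty$.

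Suppose that $y$ is bounded. Then $V_0'(y)\ge c>0$. As $r$ is positive and concave, $r(s')\ge r(s)/2$ for $s'\in[s/2,s]$, and (\ref{y}) gives $Ay'\ge cs/8$. On the other hand, (\ref{SA}) gives $(r^2A')'\le Cr^2$. Since $r$ is non-decreasing, $A\le C(1+s)^2$. Thus $y'\ge c's/(1+s)^2$, which is not integrable.

This contradiction shows that $y\to\infty$, and hence $W\to-\infty$. By (\ref{S}), $Arr'$ eventually becomes negative. This contradicts $r'\ge0$. $\diamondsuit$

\begin{prop}\label{Positive}
Let $Q=\Lambda=0$ and $V\ge0$, and consider an admissible static solution. If $s_*=\infty$, then $V(\phi_*)=0$. If $s_*<\infty$, then $A'(s_*)<0$ and $\phi'$ is bounded.
\end{prop}
\textbf{Proof}. By (\ref{SA}), $r^2A'$ is non-increasing.

Let $s_*<\infty$. Since $A(s_*)=0$, the function $r^2A'$ must become negative, so $A'(s_*)<0$. By (\ref{S}) and Lemma \ref{End}, $|A\phi'|\le C(s_*-s)$. Hence $\phi'$ is bounded.

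Now let $s_*=\infty$. We first show that $r$ is unbounded. Otherwise $r^2A'\ge0$ everywhere, because $A$ stays positive. Then (\ref{SA}) gives $\int r^2V\,ds\le r_+^2/2$ and $A\le2s$. By (\ref{S}), $Arr'\ge s-r_+^2$. So $r'$ is bounded below by a positive constant for large $s$, a contradiction. Thus $r\to\infty$, and $r'>0$ everywhere by concavity.

Following \cite{Su}, put $P=\half A|\phi'|^2-V$. By (\ref{S}) and (\ref{Constraint}),
$$\Big(\frac P{r'}\Big)'=-\frac{|\phi'|^2\,(1+3Ar'^2)}{2rr'^2}\le0 .$$
Since $P(0)=-V(\phi_*)$, we get $V\ge-P\ge c\,r'$, where $c=V(\phi_*)/r'(0)$. Then (\ref{SA}) gives $r^2A'\le C-\frac43c\,r^3$. If $c>0$, it follows that $A'\to-\infty$, which contradicts $A>0$. Hence $V(\phi_*)=0$. $\diamondsuit$

\end{document}
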